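\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\sd}{\mathsf d}
\newcommand{\be}{\mathbf e}
\newcommand{\br}{\mathbf r}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\lo}{\Pi_{\rm lo}}
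\newcommand{\hi}{\Pi_{\rm hi}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\allowdisplaybreaks

\title[The exponent $1/6$ for MHD Couette flow]{The exponent $1/6$ in the stability of Couette flow for the two-dimensional MHD equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the incompressible MHD equations on $\T\times\R$ near Couette flow and a constant magnetic field $(\beta,0)$, for any $\beta\ne0$ and comparable viscosity $\nu$ and resistivity $\mu$. For every $\gamma>1/6$, we prove that perturbations of size $\nu^\gamma$ in a sufficiently high Sobolev space are globally stable, with enhanced dissipation and inviscid damping. The best exponent known before was $1/3$. For data with zero horizontal mean, the solution stays uniformly bounded in Sobolev norms that follow the Couette flow, and we show that this bound fails for every $\gamma<1/6$. The proof uses the magnetic potential as a coordinate, which removes the leading echo. Low horizontal frequencies are then controlled by a normal form, and high ones by the conservation of wave action.
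\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the MHD system
\begin{equation}\label{MHD}
\begin{cases}
\p_tU+U\cdot\nabla U+\nabla P=\nu\Delta U+B\cdot\nabla B,\\
\p_tB+U\cdot\nabla B=\mu\Delta B+B\cdot\nabla U,\\
\diver U=\diver B=0,
\end{cases}\qquad(x,y)\in\T\times\R,
\end{equation}
where $\T=\R/2\pi\mathbb Z$, $\nu$ is the viscosity and $\mu$ is the resistivity. We put $U=(y,0)+u$ and $B=(\beta,0)+b$ with $\beta\ne0$, and write $\p_\tau=\p_t+y\p_x$. The divergence-free perturbations solve
\begin{equation}\label{pert}
\begin{cases}
\p_\tau u+u^2e_1-\beta\p_xb-\nu\Delta u+\nabla P=b\cdot\nabla b-u\cdot\nabla u,\\
\p_\tau b-b^2e_1-\beta\p_xu-\mu\Delta b=b\cdot\nabla u-u\cdot\nabla b,\\
(u,b)|_{t=0}=(u_{\rm in},b_{\rm in}).
\end{cases}
\end{equation}
The transition threshold problem, in the form given by Bedrossian--Germain--Masmoudi \cite{BGM}, asks for the smallest $\gamma$ such that data of size $\nu^\gamma$ in a given norm are stable.

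For the two-dimensional Navier--Stokes equations in Sobolev spaces, Bedrossian--Vicol--Wang \cite{BVW} obtained $\gamma=1/2$. Masmoudi--Zhao \cite{MZ} and Wei--Zhang \cite{WeiZ} lowered this to $1/3$. At that size, a nonlinear echo on the enhanced dissipation time scale $\nu^{-1/3}$ becomes comparable to the mode that produces it.

For MHD, the first threshold was proved by Liss \cite{Liss} in three dimensions. In two dimensions and for $\nu=\mu$, the results of Dolce \cite{Dol} and Wang--Zhang \cite{WZ} give the exponents $2/3$ and $1/2$. These papers and \cite{KnoNR} also treat very different values of $\nu$ and $\mu$. Knobel \cite{KnoE} reached $1/3$ with a logarithmic loss, for all $\beta\neq0$. Wu--Yu--Zhu \cite{WYZ} removed the logarithm, for data in $H^N$ with $N>10$, under the condition $|\beta|\ge(\nu+\mu)/(3\sqrt{\nu\mu})$. To our knowledge this is the best result so far. The echo model in \cite{KnoE} suggests that $1/3$ cannot be lowered. Similarly, stability of the ideal system for Gevrey data of size $\eps$ was proved in \cite{KnoI} up to times of order $\eps^{-1}$, and this time was expected there to be optimal.

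We show that the exponent for \eqref{pert} can be lowered to any $\gamma>1/6$. Let $f_0$ be the average of $f$ in $x$, let $f_{\ne}=f-f_0$, and set
\[
\Gamma=\p_y+t\p_x,\qquad\Lambda_t^2=1-\p_x^2-\Gamma^2,\qquad\av t=\sqrt{1+t^2}.
\]
The averages of the data are horizontal vectors, which we denote by $u_\circ(y)e_1$ and $b_\circ(y)e_1$.

\begin{theorem}\label{main}
Fix $\beta\ne0$, $R\ge1$, $\gamma>1/6$ and $s\in\mathbb N$. There are $N\in\mathbb N$ and $\delta_0,c,C>0$, depending only on these numbers, for which the following holds. Let
\begin{equation}\label{ratio}
0<\nu,\mu\le1,\qquad R^{-1}\le\mu/\nu\le R,
\end{equation}
and let the data be divergence free with $\eps:=\|(u_{\rm in},b_{\rm in})\|_{H^N}\le\delta_0\nu^\gamma$. Put
\[
\eps_\circ=\|(u_\circ,b_\circ)\|_{H^N},\qquad\Omega_*(t)=1+\eps_\circ\min\{t,\nu^{-1/3}\}.
\]
Then \eqref{pert} has a unique global solution. For all $t\ge0$ and $0\le j\le s$, it satisfies $\|(u,b)\|_{L^\infty}\le C\eps$ and
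\begin{align}
\|(u_0,b_0)\|_{H^j}+e^{c\nu^{1/3}t}\|\Lambda_t^j(u_{\ne},b_{\ne})\|_{L^2}&\le C\eps\,\Omega_*^j,\label{est1}\\
\av te^{c\nu^{1/3}t}\|\Lambda_t^j(u^2,b^2)\|_{L^2}&\le C\eps\,\Omega_*^j.\label{est2}
\end{align}
\end{theorem}

For fixed $\beta$, the condition in \cite{WYZ} implies \eqref{ratio} with $R=9\beta^2$. The factor $\Omega_*$ accounts for the shearing of the waves by the initial mean. When the mean is small, we obtain a uniform bound of the type proved in \cite{WYZ}.

\begin{corollary}\label{cor}
If in addition $\eps_\circ\le\nu^{1/3}$, and in particular if the data have zero mean, then
\begin{equation}\label{unif}
\sup_{t\ge0}\|\Lambda_t^s(u,b)(t)\|_{L^2}\le C\eps.
\end{equation}
\end{corollary}

This follows from $\Omega_*\le2$. Our second theorem shows that $1/6$ is the optimal exponent for \eqref{unif} when $s\ge10$, however smooth the data are.

\begin{theorem}\label{sharp}
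Fix $\beta\ne0$ and $R\ge1$. There is a divergence-free pair $(u_*,b_*)\in\bigcap_NH^N$ with zero horizontal mean and the following property. Let $\nu,\mu,\eps\to0$ along a sequence satisfying \eqref{ratio} and $\eps\nu^{-1/6}\to\infty$. Then the solutions with data $\eps(u_*,b_*)$ satisfy
\[
\eps^{-1}\sup_t\|\Lambda_t^{10}(u,b)(t)\|_{L^2}\to\infty.
\]
\end{theorem}

\begin{remark}
We do not treat the endpoint $\gamma=1/6$. Theorem~\ref{sharp} concerns the estimate \eqref{unif}, and does not decide whether weaker conclusions, such as the case $j=0$ of \eqref{est1}, hold for larger data. Unlike \cite{WYZ}, we lose derivatives, our $N$ is large and depends on $\gamma$, and our constants are not uniform in $\beta$.
\end{remark}

We now describe the proof. Let $Z^\pm=u\mp b$. These fields propagate along $\p_\tau\pm\beta\p_x$, and echoes come from the term $Z^{\mp,2}\p_yZ^\pm$, in which $\p_yZ^\pm$ has size $\eps t$. If $\alpha$ is the potential of $b$, the ideal linear equations give
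\[
Z^{\mp,2}=-\beta^{-1}(\p_\tau\pm\beta\p_x)\alpha .
\]
The echo term is thus a total derivative along the characteristics of $Z^\pm$. It describes a reversible displacement of the field lines, and it disappears when the magnetic potential is used as the vertical coordinate. This change of variables is known from the work of Liu--Xie--Yang \cite{LXY} on MHD boundary layers.

We first build an approximate solution of arbitrarily high order, as in Grenier's method \cite{Gre}; see \cite{NZ} for a related quasi-linearization near Couette flow. It then suffices to bound the linearized flow by some power of $\nu^{-1}$. In the new coordinates, the perturbation of the Couette operator has size $\eps$ and loses one derivative in $x$. A normal form \cite{Sha} based on the Alfv\'en oscillations, which are also exploited in \cite{WYZ}, reduces its effect to a growth rate $\eps^2$. This rate is below $\nu^{1/3}$ when $\gamma>1/6$.

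The normal form loses further derivatives in $x$. To recover them, we use the variational structure of ideal MHD \cite{New} and the associated wave action \cite{Dew}. The action has a sign on waves of positive time frequency. This lets us bound all high horizontal frequencies by the low ones, with a polynomial loss.

Section~\ref{s2} introduces the unknowns and deduces Theorem~\ref{main} from three propositions. The approximate solution is built in Section~\ref{s3}. Section~\ref{s4} derives the equations in flux coordinates, and Section~\ref{s5} proves the linear estimate. Section~\ref{s6} completes the proof of stability, and Section~\ref{s7} proves Theorem~\ref{sharp}.

\section{The amplitudes and the bootstrap estimate}\label{s2}

\subsection{Notations}
We may assume $\beta>0$, $\eps>0$, $\delta_0\le1$ and $\gamma=\frac16+6\delta$ with $0<\delta\le10^{-2}$. Set
\begin{gather*}
\lambda=\nu^{1/3},\quad K=\nu^{-\delta},\quad\varrho=\lambda^{1/2}K^{-5},\quad\ell=\log(1/\nu),\quad T=\ell/\lambda,\quad\nu_-=\min\{\nu,\mu\},\\
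\Omega(t)=1+\eps_\circ t,\qquad\omega(t)=\varrho+\av t^{-1},\qquad E(t)=e^{-\nu_-t^3/3}.
\end{gather*}
Unless stated otherwise, $\nu\le\nu_0$ for a small constant $\nu_0$. Then $K$ dominates every fixed power of $\ell$, and
\begin{equation}\label{par}
\eps K\le\varrho,\qquad\lambda K\le\varrho\le K^{-5},\qquad\varrho^2T\le K^{-9}.
\end{equation}
The Fourier variables are $(k,\eta)$. We write $\av k=\max\{1,|k|\}$ and $\kappa=|k|/\sqrt{k^2+\eta^2}$, and identify multipliers with their symbols. We also put $\nabla^\perp=(\p_y,-\p_x)$.

For $f=\sum_kf_k(t,y)e^{\ii kx}$ defined on $[0,2T]$ and a weight $m(t)>0$, we write $f=\cO(m)$ if
\[
\av k^j\big\|\p_\tau^i\Gamma^l(f_ke^{\ii kx})\big\|_{L^2\cap L^\infty}\le C_j\,m(t)\,\Omega(t)^l\qquad(i,l\le j).
\]
This means that the bound holds for each $j$, provided $N$ is large enough in terms of $j$. Only finitely many operations are performed on such functions, so a finite $N$ suffices. Note that $[\p_\tau,\Gamma]=0$ and $\cO(m)\cO(m')=\cO(mm')$.

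\subsection{The amplitude equations}
On functions with zero mean in $x$, define
\[
\sd=\p_y+|\p_x|,\qquad\be=\nabla\sd^{-1},\qquad\be^\perp=\nabla^\perp\sd^{-1}.
\]
Since $\sd^*\sd=-\Delta$, both $\be$ and $\be^\perp$ are isometries. Write $u_{\ne}=\be^\perp v_u$ and $b_{\ne}=\be^\perp v_b$. Using $[\p_\tau,\sd]=-\p_x$, the linear part of \eqref{pert} becomes
\[
\p_\tau v_u+\p_x(\sd^*)^{-1}v_u=\beta\p_xv_b+\nu\Delta v_u,\qquad
\p_\tau v_b+\p_x\sd^{-1}v_b=\beta\p_xv_u+\mu\Delta v_b.
\]
As with Knobel's adapted velocity \cite{KnoI}, we remove the terms of order $\kappa$ by setting
\[
v^\pm=v_u-\beta^{-1}\sd^{-1}v_b\mp v_b,\qquad v=(v^+,v^-).
\]
Define
\[
\mathsf S=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\mathsf N=\frac12\begin{pmatrix}\nu+\mu&\nu-\mu\\\nu-\mu&\nu+\mu\end{pmatrix},\quad
\mathsf K=\frac{\sd^{-1}}{2\beta}\begin{pmatrix}1&-1\\1&-1\end{pmatrix},\quad
\cA=\p_\tau+\beta\mathsf S\p_x.
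\]
Then $\mathsf K^2=0$ and $Z^\pm_{\ne}=\be^\perp((I-\mathsf K)v)^\pm$. The nonzero modes of \eqref{pert} are equivalent to
\begin{equation}\label{v}
(\cA+\mathsf C_E-\mathsf N\Delta-\mathsf R_E)v=-(I+\mathsf K)\big((\be^\perp)^*(Z^\mp\cdot\nabla Z^\pm)_{\ne}\big)_\pm,
\end{equation}
where
\[
(\mathsf C_Ev)^\pm=2\p_x|\p_x|(-\Delta)^{-1}v_u,\qquad(\mathsf R_Ev)^\pm=\beta^{-1}(\mu-\nu)\sd^*v_b.
\]
In particular $|\mathsf C_E|\le C\kappa^2$. For the mean, put $Z^\pm_\circ=u_\circ\mp b_\circ$ and $Z_0^{\pm,1}=Z^\pm_\circ+\p_yp^\pm$, where $p(0)=0$ and
\begin{equation}\label{p}
\p_tp-\mathsf N\p_y^2p=\mathsf N\p_yZ_\circ-\mathcal B(v,v),\qquad\mathcal B^\pm(v,v)=(Z_{\ne}^{\mp,2}Z_{\ne}^{\pm,1})_0.
\end{equation}
Finally, let $B_\circ=\beta+b_\circ$, let $A_\circ$ be a primitive of $B_\circ$, and set
\begin{equation}\label{A}
\alpha=\tfrac12(p^--p^+)+\sd^{-1}v_b,\qquad A=A_\circ(y)+\alpha.
\end{equation}
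Then $B=\nabla^\perp A$ and $\p_tA+U\cdot\nabla A=\mu\Delta A$.

\subsection{The main propositions}

\begin{proposition}[Approximate solution]\label{P1}
For each $n$ there is a pair $(\bar v,\bar p)$ on $[0,2T]$, with the same initial values as $(v,p)$, which solves \eqref{v} and \eqref{p} up to errors $\cO(\eps\nu^n)$ and satisfies
\begin{equation}\label{app}
\bar v=\cO(\eps E),\quad\cA\bar v=\cO(\eps\omega E),\quad\bar p,\ \p_y\bar p=\cO(\eps\varrho),\quad\p_t\bar p=\cO(\eps/\av t).
\end{equation}
The associated fields obey $(\bar u_{\ne},\bar b_{\ne})=\cO(\eps E)$ and $(\bar u^2,\bar b^2)=\cO(\eps E/\av t)$.
\end{proposition}

\begin{proposition}[Error estimate]\label{P2}
Given $j$ and $n'$, let $n$, then $N$ and $\nu_0^{-1}$, be large enough. Then the solution exists on $[0,T]$ and satisfies $\|(u-\bar u,b-\bar b)\|_{H^j}\le\eps\nu^{n'}$ there.
\end{proposition}

\begin{proposition}[Continuation]\label{P3}
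Given $j\ge3$ and $C_1\geq1$, there are $c_0,c,C>0$ such that the following holds for all $\nu,\mu$ as in \eqref{ratio} and $N\ge2j$. Suppose that $\eps\le c_0\lambda^{1/2}$, that $\|Z\|_{L^2\cap L^\infty}\le C_1\eps$ on $[0,t_1]$, and that
\[
\|Z_0(t_1)\|_{W^{1,\infty}}\le C_1\eps,\qquad\|Z_{\ne}(t_1)\|_{L^2}\le\eps_1\le\min\{C_1\eps,\ c_0\nu^{2j+4}\}.
\]
Then the solution is global. For $t\ge t_1$,
\[
\|Z_{\ne}(t)\|_{H^j}\le C\nu^{-j-1}(\eps\eps_1)^{1/2}e^{-c\lambda(t-t_1)},\qquad
\|Z_0(t)-e^{(t-t_1)\mathsf N\p_y^2}Z_0(t_1)\|_{H^{j-1}}\le\eps.
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Local existence and uniqueness in $H^N$ are standard; see \cite{ST}. We use the propositions with $j=s+3$ and $n'$ large in terms of $s$, together with the inequality $\|\Lambda_t^sf\|_{L^2}\le C\av t^s\|f\|_{H^s}$.

Let $\nu\le\nu_0$. On $[0,T]$ we have $\Omega\le(1+\lambda t)\Omega_*$, and hence
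\[
\Omega^iE\le C\Omega_*^ie^{-\lambda t},\qquad\varrho\,\Omega^i\le\Omega_*^i\qquad(0\le i\le s).
\]
So $(\bar u,\bar b)$ satisfies the bounds of the theorem. Since $\av T^{s+1}e^{\lambda T}\le\nu^{-s-2}$, Proposition~\ref{P2} gives the same bounds for $(u,b)$ on $[0,T]$.

At $t=T$ we have $E(T)\le\nu^{n'}$ and $\varrho\Omega\le C$. Therefore Proposition~\ref{P3} applies with $t_1=T$ and $\eps_1=C\eps\nu^{n'}$. The factor $\nu^{n'/2}$ absorbs the remaining powers of $\nu^{-1}$, and we obtain the bounds for $t\ge T$.

If $\nu>\nu_0$, we take $\delta_0$ small and apply Proposition~\ref{P3} with $t_1=0$.
\end{proof}

\section{Construction of the approximate solution}\label{s3}

\begin{lemma}\label{inv}
If $f=\cO(m)$ has zero mean, then $\sd^{-1}f$ and $(\sd^*)^{-1}f$ are $\cO(m/\av t)$, and
\[
\p_x\sd^{-1}f=-t\av t^{-2}f+\cO(m\Omega\av t^{-2}).
\]
\end{lemma}
\begin{proof}
On the mode $k$, the operator $\sd^{-1}$ is a convolution in $y$ with a kernel of $L^1$ norm $1/|k|$. It commutes with $\Gamma$, and $[\p_\tau,\sd^{-1}]=\p_x\sd^{-2}$. Thus $\sd^{-1}f=\cO(m)$. The identity
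\[
t\p_x\sd^{-1}f=-f+(\Gamma+|\p_x|)\sd^{-1}f
\]
improves a bound $\cO(m')$ for $\sd^{-1}f$ to $\cO((m+\Omega m')/\av t)$. Since $\Omega^2\le C\av t$ by \eqref{par}, two applications give $\cO(m/\av t)$. A third gives the expansion. The proof for $\sd^*$ is the same.
\end{proof}

Suppose that $v=\cO(m)$. By the lemma, $\mathsf C_Ev=\cO(m\av t^{-2})$ and
\begin{equation}\label{Zv}
Z_{\ne}^{\pm,1}=v^\pm+\cO(m/\av t),\qquad Z^{\pm,2}=t\av t^{-2}v^\pm+\cO(m\Omega\av t^{-2}).
\end{equation}
Also, $(\be^\perp)^*F=F^1+\cO(m/\av t)$ for a mean-free vector field $F=\cO(m)$. The stream function $\phi$ of $Z^\pm_{\ne}$ is $\cO(m/\av t)$, so for $g=\cO(m')$
\begin{equation}\label{null}
Z_{\ne}^\pm\cdot\nabla g=\Gamma\phi\,\p_xg-\p_x\phi\,\Gamma g=\cO(mm'\Omega/\av t).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{P1}]
For a constant $m$, say that $(v,p)$ has \emph{size} $m$ if
\[
v=\cO(mE),\qquad\cA v=\cO(m\omega E),\qquad p,\ \p_yp=\cO(m\varrho).
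\]

\emph{Step 1. Splitting of \eqref{v}.} Take smooth functions $\theta_1,\theta_2$ of $t/K$, with values in $[0,1]$. Let $\theta_1=1$ for $t\le K$ and $\theta_1=0$ for $t\ge2K$. Let $\theta_2=0$ for $t\le2K$ and $\theta_2=1$ for $t\ge3K$. Put
\[
\mathsf c_\circ=\operatorname{diag}(u_\circ+b_\circ,\,u_\circ-b_\circ),\qquad
\mathcal M=\cA+\theta_1\mathsf C_E+\theta_2\mathsf c_\circ\p_x-t^2\mathsf N\p_x^2 .
\]
Then \eqref{v} reads $\mathcal Mv=\mathcal N_1v+\mathcal N_2(v,v)+\mathcal N_3(p,v)$, with $\mathcal N_1$ linear and $\mathcal N_2,\mathcal N_3$ bilinear. The operator $\mathcal N_1$ consists of
\[
(\theta_1-1)\mathsf C_E,\qquad(\theta_2-1)\mathsf c_\circ\p_x,\qquad\mathsf N(\Delta-t^2\p_x^2)+\mathsf R_E,
\]
and the other interactions with $Z_\circ$. These four terms multiply a weight by
\[
t^{-2}\mathbf1_{t\ge K},\qquad\eps\mathbf1_{t\le3K},\qquad\nu\av t\Omega,\qquad\eps/\av t,
\]
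respectively. For pairs of sizes $m$ and $m'$, \eqref{Zv} and \eqref{null} give $\mathcal N_2(v,v')=\cO(mm'\Omega E/\av t)$ and $\mathcal N_3(p,v')=\cO(mm'\varrho E)$. By \eqref{par},
\begin{equation}\label{N}
\mathcal N_1v=\cO\Big(\frac{mE}{K\av t}\Big),\qquad
\mathcal N_2(v,v'),\ \mathcal N_3(p,v')=\cO\Big(\frac{mm'E}{\eps K\av t}\Big).
\end{equation}

\emph{Step 2. Solving for $v$.} On $[0,2K]$ we have $\Omega\approx E\approx1$. In the variables $(x-ty,y)$, the operator $\mathcal M$ is an ODE at each Fourier frequency, with growth rate at most $C\kappa^2$. Since $\int\kappa^2(k,\eta-kt)\dd t\le\pi$, its propagator is bounded in every norm $\|\Lambda_t^j\cdot\|_{L^2}$.

On $[2K,2T]$, the function $e^{\ii kty}v_k$ solves an ODE at each $(k,y)$, with operator
\[
\p_t+\ii k(\beta\mathsf S+\theta_2\mathsf c_\circ(y))+k^2t^2\mathsf N.
\]
The propagator from $t'$ to $t$ has norm at most $E(t)/E(t')$. By Duhamel's formula, each derivative in $y$ costs at most $C|k|\Omega(t)$.

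In both ranges, $\p_\tau$ derivatives are read off from the equation. Since $\nu t^2\le\varrho$, we conclude two things. The solution of $\mathcal Mv=0$ with the given data has size $\eps$. The solution of $\mathcal Mv=\cO(mE/\av t)$ with zero data has size $m\ell$.

\emph{Step 3. Solving for $p$.} The source $\mathsf N\p_yZ_\circ$ in \eqref{p} contributes $\cO(\nu T\eps)$ to $p$ and $\p_yp$. Now let $v,v'$ have sizes $m,m'$. By \eqref{Zv}, each component of $\mathcal B(v,v')$ is, up to exchanging $v$ and $v'$,
\[
t\av t^{-2}(v^+v'^-)_0+\cO(mm'\Omega\av t^{-2}).
\]
The bounds on $\cA v$ and $\cA v'$ give
\[
\p_t(v^+\p_x^{-1}v'^-)_0=2\beta(v^+v'^-)_0+\cO(mm'\omega).
\]
We have $\Omega/\av t\le C\omega$ and $\nu\Omega^2\le C\omega$. Hence there is $q=\cO(mm'/\av t)$, with $q(0)=0$, such that
\[
\mathcal B(v,v')=(\p_t-\mathsf N\p_y^2)q+\cO(mm'\omega/\av t).
\]
The last term and its derivative in $y$ are $\cO(mm'\omega^2)$, and $\int_0^{2T}\omega^2\dd t\le C$. The heat flow is bounded on $L^2\cap L^\infty$, and $\Omega$ is increasing. So the contribution of $\mathcal B(v,v')$ to $p$ and $\p_yp$ is $\cO(mm')$. By \eqref{par}, it has size $mm'/(\eps K)$.

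\emph{Step 4. Iteration.} We apply Picard iteration to $\mathcal Mv=\mathcal N_1v+\mathcal N_2+\mathcal N_3$ and \eqref{p}, starting from $(0,0)$. The first iterate has size $\eps$. By \eqref{N} and Steps 2 and 3, the $i$th further increment has size $\eps(\ell/K)^i$. After finitely many steps the residual is $\cO(\eps\nu^n)$. The bound for $\p_t\bar p$ follows from \eqref{p}, and the bounds for the fields follow from \eqref{Zv}.
\end{proof}

We denote by $\bar U,\bar B,\bar\alpha,\bar A$ the quantities built from $(\bar v,\bar p)$. They satisfy the momentum equation, with some pressure, and the equation for $A$, both up to errors $\cO(\eps\nu^n)$.

\section{Derivation of the equations in flux coordinates}\label{s4}

\subsection{The nonlinear system}
As long as $B^1\ge\beta/2$, define $h(t,x,z)$ by $A(t,x,h)=A_\circ(z)$, and let $X=(x,h)$. In this section and the next, functions of $(t,x,y)$ are composed with $X$. The operators $\p_\tau,\nabla,\Delta,\be$ and all multipliers are now defined with $z$ in place of $y$, and $\Delta_X$ is the pullback of the physical Laplacian. Put
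\[
J=h_z,\qquad\upsilon=U^1-z,\qquad H=(h_x,\,J-1),\qquad W=(h_x\upsilon-U^2,\,J\upsilon),\qquad Y=(H,W).
\]
Then $B=B_\circ(z)J^{-1}(1,h_x)$. The material derivative is $\p_\tau+\upsilon\p_x+\sigma\p_z$, where $\sigma=\mu B_\circ^{-1}\Delta_XA$. Explicitly,
\begin{equation}\label{sigma}
J\sigma=\mu\Big(-\p_xH_1+\p_z\frac{1+H_1^2}J+\frac{b_\circ'}{B_\circ}\,\frac{1+H_1^2}J\Big).
\end{equation}
Define the Lagrangian
\[
L(z,H,W)=\frac{W_2^2+(H_1W_2-JW_1)^2-B_\circ^2(1+H_1^2)}{2J},\qquad J=1+H_2,
\]
and the viscous terms
\[
\mathcal F=\nu\Delta_XU-\sigma\p_zU,\qquad
V=\big(U^2\p_z(J\sigma)-J\mathcal F^2,\ \ X_x\cdot\mathcal F-U^2\p_x(J\sigma)\big).
\]

\begin{lemma}\label{flux}
A solution of \eqref{MHD} satisfies
\begin{gather}
\p_xH_2=\p_zH_1,\qquad\p_xW_2-\p_zW_1=H_1,\qquad\p_\tau h=-W_1-J\sigma,\label{con}\\
\p_\tau H+\p_xW=-\nabla(J\sigma),\qquad\p_\tau L_W-\p_xL_H=\nabla^\perp P+V.\label{sys}
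\end{gather}
\end{lemma}
\begin{proof}
The first identity in \eqref{con} is clear. The second is incompressibility, which reads $\p_x(JU^1)+\p_z(U^2-h_xU^1)=0$. The third says that the material derivative of $h$ is $U^2$. Taking its gradient and using $[\p_z,\p_\tau]=\p_x$ gives the first equation of \eqref{sys}.

The momentum equation is
\[
(\p_\tau+\upsilon\p_x)U-B_\circ^2J^{-1}\p_x(J^{-1}X_x)+(\nabla_{x,y}P)\circ X=\mathcal F.
\]
Take its scalar products with $X_z=(0,J)$ and $X_x=(1,h_x)$, and use the first equation of \eqref{sys}. This yields
\begin{align*}
\p_\tau(JU^2)+\p_x\Big(J\upsilon U^2-\frac{B_\circ^2h_x}J\Big)&=-P_z-V_1,\\
\p_\tau(\upsilon+h_xU^2)+\p_x\Big(\frac{\upsilon^2-(U^2)^2}2+\upsilon h_xU^2-\frac{B_\circ^2(1+h_x^2)}{2J^2}\Big)&=-P_x+V_2.
\end{align*}
The four differentiated quantities on the left are $-L_{W_1}$, $L_{H_1}$, $L_{W_2}$ and $-L_{H_2}$.
\end{proof}

The same formulas hold for the approximate solution, with its residuals added to $\sigma$ and $\mathcal F$. By \eqref{sigma} and \eqref{con},
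\begin{equation}\label{visc}
-\nabla(J\sigma)=\mu\Delta H+\nu\mathcal V_1,\qquad V=\nu\Delta W+\nu\mathcal V_2.
\end{equation}
Here, with $Y'=(Y,b_\circ)$, each $\mathcal V_i$ is a finite sum of constant multiples of $b_\circ''$ and of terms
\[
g(Y')\p Y',\qquad g(Y')\p Y'\p Y',\qquad g(Y')\p^2Y',
\]
where $g$ is smooth near $0$, and $g(0)=0$ in terms of the last type.

\subsection{A class of operators}
Let $\mathsf A(t)$ be a family of operators on $L^2(\T\times\R)$. We write $\mathsf A\in\Op(m)$ if $\mathsf A$ and its iterated commutators with $\p_\tau$, $\p_x$ and $\lambda\p_z$ have norm at most $Cm(t)$. The convention on the number of commutators is the same as for $\cO$. Functions are identified with multiplication operators. A multiplier $a(k,\eta)$ belongs to $\Op(m)$ if $|(k\p_\eta)^ja|\le C_jm$ for all $j$. These classes are stable under products and adjoints, and $I+\Op(\varrho)$ is stable under inversion. Put
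\[
\cD=(\lambda-\nu\Delta)^{1/2},\qquad D_\tau=-\ii\p_\tau,\qquad\|f\|_{H_\tau^r}=\|\av{D_\tau}^rf\|_{L^2(\R\times\T\times\R)}.
\]

\begin{lemma}\label{calc}
Let $\mathsf A\in\Op(m)$ with $m$ constant, and fix $r\in\R$. Then $\av k^r\mathsf A\av k^{-r}$ and $\cD^{\pm1}\mathsf A\cD^{\mp1}$ belong to $\Op(m)$. If $\mathsf A$ is defined for all $t\in\R$, its norm on $H^r_\tau$ is at most $Cm$. If moreover $\chi$ is smooth and $\chi'$ has compact support, then $[\chi(D_\tau),\mathsf A]$ maps $H_\tau^{-r}$ to $H^r_\tau$ with norm at most $Cm$.
\end{lemma}
\begin{proof}
Let $\Pi_i$ be the spectral projection on $[i,i+1)$ of either $-\ii\p_x$ or $D_\tau$. The commutator bounds give $\|\Pi_i\mathsf A\Pi_j\|\le C_lm\av{i-j}^{-l}$ for every $l$. The blocks of $[\chi(D_\tau),\mathsf A]$ vanish unless $|i|+|j|\le C\av{i-j}$. Schur's test now proves all the claims except the one about $\cD$.

For that claim, let $(\cD_0,\cD_1,\cD_2)=\lambda^{1/2}(1,\lambda\p_x,\lambda\p_z)$, so that $\cD^2=\sum\cD_i^*\cD_i$. Then
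\[
\cD\mathsf A\cD^{-1}=\sum_i\cD^{-1}\cD_i^*\big(\mathsf A\cD_i+[\cD_i,\mathsf A]\big)\cD^{-1}.
\]
Here $\cD_i\cD^{-1}\in\Op(1)$ and $[\cD_i,\mathsf A]\in\Op(\lambda^{1/2}m)$. The other conjugation follows by taking adjoints.
\end{proof}

We call an operator \emph{negligible} if it is a finite sum of operators in
\[
\Op(\varrho^2),\qquad\cD\Op(\varrho)\cD,\qquad\mathsf m\Op(\varrho),\qquad\Op(\varrho)\mathsf m,
\]
where $\mathsf m$ stands for multipliers with $|\mathsf m|\le\kappa+\av t^{-1}$. In particular, elements of $\Op(\varrho\omega)$ are negligible.

\begin{lemma}\label{back}
On $[0,2T]$ we have $\bar Y\in\Op(\varrho)$. There are functions $g^\pm\in\Op(\varrho)$, with zero mean in $x$, such that
\[
\bar W_2\pm\beta\bar H_2-u_\circ(z)-g^\pm\in\Op(\varrho\omega),\qquad(\p_\tau\pm\beta\p_x)g^\pm\in\Op(\varrho\omega).
\]
\end{lemma}
\begin{proof}
We omit the bars. By \eqref{A}, \eqref{app} and Lemma~\ref{inv}, we have $\alpha=\cO(\eps\omega)$, $\p_y\alpha=\cO(\eps)$ and $\p_x\alpha,\p_\tau\alpha=\cO(\eps/\av t)$. For a function $\phi(t,x,y)$, the chain rule gives
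\begin{equation}\label{chain}
\begin{gathered}
\p_x(\phi\circ X)=\p_x\phi+h_x\p_y\phi,\qquad\lambda\p_z(\phi\circ X)=\lambda J\p_y\phi,\\
\p_\tau(\phi\circ X)=\p_\tau\phi+(z-h)\p_x\phi+(\p_\tau h)\p_y\phi,
\end{gathered}
\end{equation}
with Eulerian derivatives of $\phi$ on the right. Differentiating $A_\circ(h)+\alpha\circ X=A_\circ(z)$, we get
\[
h_x=-\frac{\p_x\alpha}{B^1},\qquad\p_\tau h=-\frac{\p_\tau\alpha+(z-h)\p_x\alpha}{B^1},\qquad J=\frac{B_\circ(z)}{B^1}.
\]
The derivative $\p_y=\Gamma-t\p_x$ maps $\cO(m)$ to $\cO(\av tm)$, and $\lambda t\le2\ell$. By induction on the number of derivatives, $\phi=\cO(m)$ implies $\phi\circ X\in\Op(m)$ up to powers of $\ell$. These powers are absorbed by $\eps K\le\varrho$, and the same induction gives
\[
h-z\in\Op(\varrho\omega),\qquad h_x,\ \p_\tau h\in\Op(\varrho/\av t),\qquad Y\in\Op(\varrho).
\]
By \eqref{Zv}, modulo $\Op(\varrho\omega)$ we have
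\[
W_2=u_\circ+\tfrac12(v^++v^-)\circ X,\qquad\beta H_2=\tfrac12(v^+-v^-)\circ X.
\]
Put $g^\pm=\p_x\big((\p_x^{-1}v^\pm)\circ X\big)$. Then $g^\pm-v^\pm\circ X\in\Op(\varrho^2)$ by \eqref{chain}. The last claim follows from \eqref{chain} and the bound on $\cA v$.
\end{proof}

\subsection{The equation for the error}
A tilde denotes the difference between the exact and the approximate quantity at the same point $(t,x,z)$. On the mode $k=0$ we set $\be=e_2$. Define
\[
a=\be^*\tilde H,\qquad w=\be^*\tilde W,\qquad\varpi=\be^*\widetilde{L_W},\qquad f=(f^+,f^-)=(\varpi+\beta a,\ \varpi-\beta a).
\]

\begin{lemma}\label{err}
As long as $\|\tilde Y\|_{H^4}\le\nu$, we have $\|\tilde Y\|_{L^2}\le C\|f\|_{L^2}$ and
\begin{equation}\label{lin}
(\cA+\mathsf C-\mathsf N\Delta+\mathsf S\p_x\mathsf P-\cD\mathsf R\cD)f=F,\qquad f(0)=0,
\end{equation}
with $\|F\|_{L^2}\le C\nu^{-C'}(\|\tilde Y\|_{H^4}^2+\eps\nu^n)$ for an absolute constant $C'$. The operators are defined on $[0,2T]$, depend only on the approximate solution, and have the following properties.
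\begin{enumerate}
\item[(a)] $\mathsf C\in\Op(1)$ is a multiplier, $|\mathsf C|\le C\kappa^2$, and $\mathsf S\mathsf C$ is skew-adjoint.
\item[(b)] $\mathsf P,\mathsf R\in\Op(\varrho)$, and $\mathsf P$ is self-adjoint.
\item[(c)] $\mathsf S\mathsf P-\mathsf c_\circ-\mathsf G$ is negligible, where
\[
\mathsf G=\begin{pmatrix}g^-&g^+-g^--b_\circ\\g^--g^++b_\circ&g^+\end{pmatrix}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The first two identities in \eqref{con} are linear. They give
\[
\tilde H=\be a,\qquad\tilde W=\be w+\br a,\qquad\br=\nabla^\perp(-\Delta)^{-1}\p_x\sd^{-1},
\]
with $\br=0$ for $k=0$. We have $\be,\br\in\Op(1)$, $\be^*\br=0$ and $|\be-e_2|+|\br|\le C\kappa$. A direct computation shows that
\[
[\p_\tau,\be]=\be\,\mathsf j-\p_x\br,\qquad\mathsf j=\p_x|\p_x|(-\Delta)^{-1}=-\mathsf j^*.
\]
Apply $\be^*$ to the difference of the two systems \eqref{sys}. This eliminates the pressure. By \eqref{visc}, we get, up to the residuals,
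\begin{align*}
(\p_\tau+\mathsf j)a+\p_xw&=\mu\Delta a+\nu\be^*\tilde{\mathcal V}_1,\\
(\p_\tau+\mathsf j)\varpi-\p_x\big(\be^*\widetilde{L_H}+\br^*\widetilde{L_W}\big)&=\nu\Delta w+\nu\be^*\tilde{\mathcal V}_2.
\end{align*}

Let $\mathcal Q(a,w)$ be the integral of one half of the Hessian of $L$ at $\bar Y$, evaluated on $(\be a,\be w+\br a)$. Up to terms quadratic in $\tilde Y$,
\[
\varpi=\mathcal Q_w,\qquad\be^*\widetilde{L_H}+\br^*\widetilde{L_W}=\mathcal Q_a.
\]
Since $\mathcal Q_{ww}\in I+\Op(\varrho)$, we can take the Legendre transform $\mathcal E(a,\varpi)$ of $\mathcal Q$ in $w$. Again up to quadratic terms, $w=\mathcal E_\varpi$ and $\mathcal Q_a=-\mathcal E_a$. All quadratic terms and residuals are put into $F$. At most two spatial derivatives, and no time derivative, fall on them. This gives the bound for $F$, and also $\|\tilde Y\|_{L^2}\le C\|f\|_{L^2}$.

In terms of $f$, the left-hand sides become $(\p_\tau+\mathsf j)f+2\beta\mathsf S\p_x\mathcal E''f$, where $\mathcal E''$ is the self-adjoint Hessian of $\mathcal E$ with respect to $f$. When $\bar Y=0$ and $b_\circ=0$, the form $\mathcal E$ is
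\[
\mathcal E_0=\tfrac12\big(\|\varpi\|^2+\beta^2\|a\|^2-\|\br a\|^2\big).
\]
So (a) holds with $\mathsf C=\mathsf j+\mathsf S\p_x(2\beta\mathcal E_0''-\beta)$. We take $\mathsf P=2\beta(\mathcal E''-\mathcal E_0'')$, which lies in $\Op(\varrho)$.

The linearizations of $\nu\mathcal V_i$, and the term $\nu\Delta(w-\varpi)$, are sums of operators
\[
\lambda\Op(\varrho)(\lambda\nabla)^{\iota},\qquad|\iota|\le2.
\]
For the first-order terms with $g(0)\neq0$, this uses $\lambda\le\varrho$. By Lemma~\ref{calc}, the sum has the form $\cD\mathsf R\cD$. This proves (b).

Modulo negligible operators, we may keep in $\mathsf P$ only the part linear in $(\bar Y,b_\circ)$, and replace $\be$ by $e_2$ and $\br$ by $0$. The remaining terms of $L$ are at least quadratic in $(H_1,W_1)$, so only $(W_2^2-B_\circ^2)/(2J)$ contributes. Its cubic part is
\[
-\tfrac12W_2^2H_2+\tfrac12\beta^2H_2^3-\beta b_\circ H_2^2.
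\]
Hence $\mathcal E-\mathcal E_0$ reduces to
\[
\int\Big(\tfrac12\bar H_2\varpi^2+\bar W_2\varpi a+\big(\beta b_\circ-\tfrac32\beta^2\bar H_2\big)a^2\Big).
\]
The corresponding part of $(\mathsf S\mathsf Pf)^\pm$ is
\[
(\bar W_2\mp\beta\bar H_2\pm b_\circ)f^\pm\pm(2\beta\bar H_2-b_\circ)f^\mp .
\]
Now (c) follows from Lemma~\ref{back}.
\end{proof}

\section{The linear estimate}\label{s5}

The goal of this section is the following bound.

\begin{proposition}\label{L}
Under \textup{(a)--(c)}, the solution of \eqref{lin} satisfies
\[
\sup_{0\le t\le t_*}\|f(t)\|_{L^2}\le\nu^{-8}\|F\|_{L^2(0,t_*;L^2)}\qquad(t_*\le T).
\]
\end{proposition}

\subsection{The energy estimate near a shear}
Put $\cX=(\cD^2+\kappa^2+\av t^{-2})^{1/2}$. The weight in the next lemma is of the type used in \cite{BGM,BVW}.

\begin{lemma}\label{energy}
Assume only \eqref{ratio}. Let $\mathsf C$ be a multiplier with $|\mathsf C|\le C_0\kappa^2+\frac12\nu_-(k^2+\eta^2)$. Let $\mathsf c(t,z)$ be a bounded real diagonal matrix with $\|\p_z\mathsf c\|_{L^\infty}\le c_1\lambda^{1/2}$, where $c_1$ is small in terms of $C_0$ and $R$. There is a scalar multiplier $m\approx1$ such that mean-free solutions of $(\cA+\mathsf c\p_x+\mathsf C-\mathsf N\Delta)f=F$ satisfy
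\[
\frac{\dd}{\dd t}\|mf\|_{L^2}^2+c\|\cX f\|_{L^2}^2\le C\|\cX^{-1}F\|_{L^2}^2.
\]
\end{lemma}
\begin{proof}
Let $\xi=\eta/k$ and $m^2=e^\Psi$, where
\[
\Psi=(2C_0+1)\arctan\xi+\arctan(\lambda\xi)-\arctan t.
\]
Then
\[
-[\p_\tau,\Psi]=(2C_0+1)\kappa^2+\frac\lambda{1+\lambda^2\xi^2}+\av t^{-2},\qquad\frac\lambda{1+\lambda^2\xi^2}+\nu\xi^2\ge\frac\lambda2.
\]
This proves the lemma, apart from the term $\av{[m^2,\mathsf c]\p_xf,f}$.

For $\zeta\ge1$ we have
\[
\arctan(\xi/\zeta)=\frac12\sum_\pm\int_\zeta^\infty(\xi\pm\ii r)^{-1}\dd r,
\]
where the two terms are added before integrating. Moreover,
\[
[(\xi\pm\ii r)^{-1},\mathsf c]\p_x=-(\xi\pm\ii r)^{-1}(\p_z\mathsf c)(\xi\pm\ii r)^{-1},\qquad\int_1^\infty\frac{\dd r}{r^2+\xi^2}\le C\kappa.
\]
Together with $[e^\Psi,\mathsf c]=\int_0^1e^{r\Psi}[\Psi,\mathsf c]e^{(1-r)\Psi}\dd r$, this bounds the remaining term by
\[
C\|\p_z\mathsf c\|_{L^\infty}\|\kappa^{1/2}f\|_{L^2}^2\le Cc_1\lambda^{1/2}\|f\|_{L^2}\|\kappa f\|_{L^2}\le Cc_1\|\cX f\|_{L^2}^2.\qedhere
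\]
\end{proof}

\subsection{Extension to all times}
By density, we may take $F$ smooth and compactly supported in $0<t<t_*$. Multiply $\mathsf P$ and $\mathsf R$ by a smooth function of $t/T$ which equals $1$ for $t\le T$ and $0$ for $t\ge2T$. Multiply $\mathsf c_\circ$, $b_\circ$ and $g^\pm$ by the same function. This preserves (a)--(c), and $(\p_\tau\pm\beta\p_x)g^\pm$ and $\p_\tau b_\circ$ lie in $\Op(\varrho\omega)$. Extend $\mathsf P$ and $\mathsf R$ to $t<0$ by a cut-off reflection of high order in the variables $(t,x-tz,z)$. This preserves (b).

Solve the parabolic system \eqref{lin} for all times, with $f=0$ for $t\le0$. For $t\ge2T$ it is an ODE at each frequency, so the Sobolev norms of $f$ grow at most polynomially. Now replace $f,F$ by $e^{-\lambda t}f,e^{-\lambda t}F$. All the norms used below are then finite, and
\[
\mathcal Lf:=(\p_\tau+\mathsf M+\mathsf C+\mathsf S\p_x\mathsf P-\cD\mathsf R\cD)f=F,\qquad\mathsf M=\beta\mathsf S\p_x+\lambda-\mathsf N\Delta.
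\]
In the rest of this section, $\|\cdot\|$ and $\av{\cdot,\cdot}$ refer to $L^2(\R\times\T\times\R;\mathbb C^2)$. We set
\[
\varphi=\av k^{-1/2}\cD f,\qquad\lo=\mathbf1_{|k|\le K},\qquad\hi=1-\lo,\qquad r=\lceil2/\delta\rceil.
\]
Note that $\nu^3\le K^{-r}\le\nu^2$.

\subsection{High horizontal frequencies}
The next lemma uses only (a) and (b).

\begin{lemma}\label{high}
We have $\|\varphi\|\le C\nu^{-1}\big(\|\lo\varphi\|+\lambda^{-1/2}\|F\|\big)$.
\end{lemma}
\begin{proof}
Let $\Xi=|k|+\cD^2$ and $\Phi=\av k^{-1/2}\cD^{-1}F$. By Lemma~\ref{calc}, the equation becomes $\mathbb L\varphi=\Phi$, where
\begin{equation}\label{LL}
\mathbb L=\av k^{-1/2}\cD^{-1}\mathcal L\cD^{-1}\av k^{1/2}=\cD^{-2}(\p_\tau+\mathsf M+\mathsf A_0+\Xi\mathsf A_1),
\end{equation}
$\mathsf A_0\in\Op(1)$ is a multiplier, and $\mathsf A_1\in\Op(\varrho)$. In particular, $\mathbb L\in\cD^{-2}\p_\tau+\Op(\nu^{-1})$ and $\cD^{-2}\in\Op(\nu^{-1})$.

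\emph{Step 1. Low time frequencies.} The symbol of $\mathsf M$ has determinant
\[
\beta^2k^2+\big(\lambda+\nu(k^2+\eta^2)\big)\big(\lambda+\mu(k^2+\eta^2)\big)\ge c\,\Xi^2.
\]
Thus $\mathsf M^{-1}\Xi\in\Op(1)$ and $\hi\mathsf M^{-1}\in\Op(K^{-1})$. Applying $\hi\mathsf M^{-1}\cD^2$ to the equation, we get
\[
\|\hi\varphi\|_{H^{-r}_\tau}\le CK^{-1}\|\varphi\|_{H_\tau^{1-r}}+C\varrho\|\varphi\|_{H^{-r}_\tau}+C\|\Phi\|.
\]
Use $\av{D_\tau}^{1-r}\le cK\av{D_\tau}^{-r}+(cK)^{1-r}$ with $c$ small. It follows that
\begin{equation}\label{strip}
\|\varphi\|_{H^{-r}_\tau}\le C\big(\|\lo\varphi\|+\|\Phi\|+\nu^2\|\varphi\|\big).
\end{equation}

\emph{Step 2. Positive time frequencies.} Let $\chi$ be smooth, with values in $[0,1]$, equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. Put $\psi=\chi(D_\tau)\hi\varphi$. Then
\[
\hi\mathbb L\psi=G:=\chi(D_\tau)\hi(\Phi-\mathbb L\lo\varphi)+\hi[\mathbb L,\chi(D_\tau)]\hi\varphi.
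\]
The term $\cD^{-2}\p_\tau$ does not contribute to $\hi\mathbb L\lo$. By Lemma~\ref{calc} and \eqref{strip},
\begin{equation}\label{G}
\|G\|\le C\nu^{-1}\big(\|\lo\varphi\|+\|\Phi\|+\nu^2\|\varphi\|\big).
\end{equation}
Let $\Sigma=\operatorname{sgn}(k)\mathsf S$. Write $\psi=\psi_e+\psi_h$ with $\Sigma\psi_e=\psi_e$ and $\Sigma\psi_h=-\psi_h$.

\emph{Step 3. The wave action.} With $f_1=\av k^{1/2}\cD^{-1}\psi$, we have
\[
\av{G,\Sigma\psi}=\av{\mathcal Lf_1,k^{-1}\mathsf Sf_1}.
\]
By (a) and (b), the operator $k^{-1}\mathsf S(\cA+\mathsf C+\mathsf S\p_x\mathsf P)$ is skew-adjoint on the range of $\hi$. It therefore drops out of the real part. The symmetric part of $\mathsf S\mathsf N$ is $\frac12(\nu+\mu)\mathsf S$. Hence
\[
\big|\av{\cD^{-2}\big(\lambda-\tfrac12(\nu+\mu)\Delta\big)\psi,\Sigma\psi}\big|\le\|G\|\|\psi\|+C\varrho\|\psi\|^2.
\]
The scalar multiplier on the left is comparable to $1$, so
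\begin{equation}\label{action}
\|\psi_h\|^2\le C\big(\|\psi_e\|^2+\|G\|\|\psi\|+\varrho\|\psi\|^2\big).
\end{equation}

\emph{Step 4. The elliptic component.} Let $\phi=\Xi^{-1}\psi$, so that $\|\phi\|\le K^{-1}\|\psi\|$. By \eqref{LL},
\[
(\p_\tau+\mathsf M)\phi=G_1,\qquad\|G_1\|\le\|G\|+CK^{-1}\|\psi\|.
\]
Pair this with $\cD^2\phi$ and use $|[\p_\tau,\cD^2]|\le\cD^2$. We obtain $\|\cD^2\phi\|\le C(\|G_1\|+\|\phi\|)$. Moving the dissipative terms to the right-hand side, we find that $\phi_e=\Xi^{-1}\psi_e$ satisfies
\[
\big\|(D_\tau+\beta|k|)\phi_e\big\|\le C\big(\|G\|+K^{-1}\|\psi\|\big).
\]
Now $|k|^{1/2}\phi_e=\mathsf a\psi$ with $\mathsf a\in\Op(K^{-1/2})$. Choose a smooth $\chi_1$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. Then
\[
\mathsf a\psi=\chi_1(D_\tau)\mathsf a\psi+[\mathsf a,\chi_1(D_\tau)]\psi.
\]
By Lemma~\ref{calc}, the part of $\mathsf a\psi$ with $D_\tau<0$ has $H^1_\tau$ norm at most $CK^{-1/2}\|\psi\|$. Thus
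\[
\av{D_\tau\phi_e,|k|\phi_e}=\av{D_\tau\mathsf a\psi,\mathsf a\psi}\ge-CK^{-1}\|\psi\|^2.
\]
Pairing $(D_\tau+\beta|k|)\phi_e$ with $|k|\phi_e$ now gives
\[
\|\psi_e\|\le\big\||k|\phi_e\big\|+\|\cD^2\phi\|\le C\big(\|G\|+K^{-1/2}\|\psi\|\big).
\]

Combining this with \eqref{action}, we get $\|\psi\|\le C\|G\|$. The same argument applies to $1-\chi$, with the roles of $\psi_e$ and $\psi_h$ exchanged. Add the two bounds, use \eqref{G}, and absorb the term $C\nu\|\varphi\|$.
\end{proof}

\subsection{Low horizontal frequencies}

\begin{lemma}\label{low}
We have $\|\lo\varphi\|\le C\nu^{3/2}\|\varphi\|+C\nu^{-4}\|F\|$.
\end{lemma}
\begin{proof}
Define
\[
\nn f_j=\|\av k^j\cX f_{\ne}\|+\lambda^{-1/2}\|\cD f_0\|.
\]
We have $\lambda^{1/2}\le\cD\le\cX\le2\lambda^{-1/2}\cD$ and $\varrho\lambda^{-1/2}=K^{-5}$. By Lemma~\ref{calc}, every negligible operator $\mathsf E$ therefore satisfies
\begin{equation}\label{neg}
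\|\av k^j\cX^{-1}\mathsf Ef\|\le CK^{-5}\nn f_j.
\end{equation}

\emph{Step 1. The mean.} The term with $\mathsf P$ is a derivative in $x$, and $\mathsf C$ vanishes at $k=0$. So
\[
(\p_t+\lambda-\mathsf N\p_z^2)f_0=(\cD\mathsf R\cD f+F)_0.
\]
The energy estimate for this heat equation gives
\begin{equation}\label{mean}
\lambda^{-1/2}\|\cD f_0\|\le CK^{-5}\nn f_{-r}+C\lambda^{-1}\|F\|.
\end{equation}

\emph{Step 2. The normal form.} Define $\mathsf T\in\av k\Op(\varrho)$ by
\[
(\mathsf Tf)^\pm=\pm\frac1{2\beta}\Big[\p_x\Big((\p_x^{-1}g^\mp)f^\pm_{\ne}+g^\pm\p_x^{-1}f^\mp_{\ne}\Big)-(g^\mp\pm b_\circ)f^\mp_{\ne}\Big]_{\ne}.
\]
Write $\cA^\pm=\p_\tau\pm\beta\p_x$, so that $\cA^\pm-\cA^\mp=\pm2\beta\p_x$. Up to terms containing $\cA^+g^+$, $\cA^-g^-$ or $\p_\tau b_\circ$, the three parts of $(\mathsf Tf)^\pm$ contribute to $([\cA,\mathsf T]f)^\pm$ the terms
\[
\p_x(g^\mp f^\pm_{\ne}),\qquad\p_x(g^\pm f^\mp_{\ne}),\qquad-\p_x\big((g^\mp\pm b_\circ)f^\mp_{\ne}\big).
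\]
Hence $[\cA,\mathsf T]f=\p_x\mathsf Gf_{\ne}+\av k\mathsf E_1f$ with $\mathsf E_1$ negligible.

Let $\mathcal L_0=\cA+\lambda+\mathsf c_\circ\p_x+\mathsf C-\mathsf N\Delta$. Then
\[
\mathcal L_0f=F+\cD\mathsf R\cD f-\p_x(\mathsf S\mathsf P-\mathsf c_\circ)f.
\]
The product of $\mathsf T$, in either order, with any of $\mathsf c_\circ\p_x$, $\mathsf S\p_x\mathsf P$, $\mathsf C$, $\mathsf N\Delta$ and $\cD\mathsf R\cD$ is $\av k^2$ times a negligible operator. By (c), the term $\p_x\mathsf Gf_{\ne}$ cancels, and we obtain
\[
\mathcal L_0(f_{\ne}+\mathsf Tf)=F_{\ne}+\mathsf TF-\p_x\mathsf Gf_0+\av k^2\mathsf E_2f
\]
with $\mathsf E_2$ negligible. Moreover,
\[
\|\av k^{-r}\cX^{-1}\p_x\mathsf Gf_0\|\le C\varrho\lambda^{-1}\|\cD f_0\|\le CK^{-5}\nn f_{-r},\qquad
\|\av k^{-r}\cX\mathsf Tf\|\le CK^{-5}\nn f_{1-r}.
\]
The operator $\mathcal L_0$ commutes with $\av k$, and its extra term $\lambda$ has a good sign. Lemma~\ref{energy}, \eqref{neg} and \eqref{mean} give
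\[
\nn f_{-r}\le CK^{-5}\nn f_{2-r}+C\lambda^{-1}\|F\|.
\]

\emph{Step 3. The loss of derivatives.} Splitting at $|k|=K^2$, we have
\[
\nn f_{2-r}\le K^4\nn f_{-r}+CK^{5-2r}\lambda^{-1/2}\|\varphi\|.
\]
Therefore $\nn f_{-r}\le CK^{-2r}\lambda^{-1/2}\|\varphi\|+C\lambda^{-1}\|F\|$. The lemma follows from $\|\lo\varphi\|\le K^r\nn f_{-r}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{L}]
Lemmas~\ref{high} and \ref{low} give $\|\varphi\|\le C\nu^{-5}\|F\|$. Also $\|f\|\le\nu^{-1/2}\|\varphi\|$. Removing the weight on $[0,T]$ costs $e^{\lambda T}=\nu^{-1}$. Finally, the plain energy estimate for \eqref{lin} is
\[
\frac{\dd}{\dd t}\|f\|_{L^2}^2\le C\nu^{-1}\|f\|_{L^2}^2+\|F\|_{L^2}^2.
\]
Integrating it gives the bound with constant $C\nu^{-7}\le\nu^{-8}$.
\end{proof}

\section{Proof of the stability estimates}\label{s6}

\begin{lemma}\label{crude}
Assume only \eqref{ratio}. If $\|Z\|_{L^\infty}\le1$ on $[0,t]$, then for integers $j\le N$
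\[
\|Z(t)\|_{H^j}\le C\nu^{-j-1}\Big(\eps+\sup_{[0,t]}\|Z\|_{L^2}\Big).
\]
In particular, the solution can be continued as long as $\|Z\|_{L^\infty}\le1$ and $\|Z\|_{L^2}$ stays bounded.
\end{lemma}
\begin{proof}
Write the nonlinear terms in divergence form. The $H^j$ energy estimate and the Moser product inequality give
\[
\frac{\dd}{\dd t}\|Z\|_{H^j}^2+\nu_-\|\nabla Z\|_{H^j}^2\le C\nu^{-1}\|Z\|_{H^j}^2.
\]
By interpolation,
\[
(C\nu^{-1}+1)\|Z\|_{H^j}^2\le\nu_-\|\nabla Z\|_{H^j}^2+C\nu^{-2j-1}\|Z\|_{L^2}^2.
\]
Gr\"onwall's inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{P2}}
We may assume $j\ge2$. Let $m$ be a large integer and take $n=2m$. Below, $C'$ denotes exponents that depend on $j$ but not on $m$. Multiplicative constants are absorbed by taking $\nu_0$ small.

Suppose that on $[0,t_*]\subset[0,T]$
\begin{equation}\label{boot}
\|Z-\bar Z\|_{L^2\cap L^\infty}\le\eps,\qquad\|\tilde Y\|_{L^2}\le\eps\nu^m.
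\end{equation}
Both quantities vanish at $t=0$. The first bound ensures $B^1\ge\beta/2$, so the flux coordinates are defined.

By Lemma~\ref{crude}, \eqref{p} and \eqref{A}, the norms of $Z$ and $\alpha$ in $H^{2j+20}$ are at most $\eps\nu^{-C'}$. The same holds for $\bar Z$ and $\bar\alpha$. By the chain rule, $\|\tilde Y\|_{H^{16}}\le\eps\nu^{-C'}$. Interpolation with \eqref{boot} gives
\[
\|\tilde Y\|_{H^4}\le\eps\nu^{3m/4-C'}.
\]
Lemma~\ref{err} and Proposition~\ref{L} now yield, for $m$ large,
\[
\|\tilde Y\|_{L^2}\le\eps\nu^{3m/2-C'}\le\tfrac12\eps\nu^m.
\]

Next, integrate the difference of the two equations for $h$ in \eqref{con}. This gives $\|\tilde h\|_{L^2}\le\eps\nu^{3m/4-C'}$. The fields $U\circ X-(z,0)$ and $B\circ X$ are smooth functions of $(Y,b_\circ)$. Hence
\[
|(Z-\bar Z)\circ X|\le C|\tilde Y|+C\big(1+\|\nabla\bar Z\|_{L^\infty}\big)|\tilde h|.
\]
It follows that $\|Z-\bar Z\|_{L^2}\le\eps\nu^{3m/4-C'}$. Interpolating with the bound in $H^{2j}$, we get
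\[
\|Z-\bar Z\|_{H^j}\le\eps\nu^{3m/8-C'}.
\]
For large $m$, this improves \eqref{boot} and gives the asserted bound. By continuity and Lemma~\ref{crude}, we can take $t_*=T$.\qed

\subsection{Proof of Proposition~\ref{P3}}
Consider an interval starting at $t_1$ on which
\begin{equation}\label{boot2}
\|Z_0\|_{W^{1,\infty}}+\|Z\|_{L^2}\le C_2\eps,\qquad\|Z_{\ne}\|_{L^\infty}\le c_2\nu,
\end{equation}
where $C_2$ is large and $c_2$ is small. These bounds hold strictly at $t_1$, by Lemma~\ref{crude} and interpolation, if $c_0$ is small.

Let $\mathsf c=\operatorname{diag}(Z_0^{-,1},Z_0^{+,1})$. We use
\[
[\mathsf c,\be^\perp]=-(\p_y\mathsf c)e_1\sd^{-1}+\be^\perp(\p_y\mathsf c)\sd^{-1},\qquad|\p_x\mathsf K|+|\p_x\sd^{-1}|\le C\kappa.
\]
These show that the terms containing $Z_0$ on the right of \eqref{v} equal $-\mathsf c\p_xv$, plus operators of norm $CC_2\eps$ composed with $\kappa$ on one side. The remaining term is a bounded operator applied to $\diver(Z_{\ne}\otimes Z_{\ne})$. Thus
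\[
(\cA+\mathsf c\p_x+\mathsf C_E-\mathsf R_E-\mathsf N\Delta)v=F,\qquad
\|\cX^{-1}F\|_{L^2}\le C(C_2c_0+c_2)\|\cX v\|_{L^2}.
\]
For $k\ne0$ we have $|\mathsf R_E|\le C\nu\sqrt{k^2+\eta^2}\le C_0\kappa^2+\frac12\nu_-(k^2+\eta^2)$. So Lemma~\ref{energy} applies, with $y$ in place of $z$, and gives
\[
\|Z_{\ne}(t)\|_{L^2}\le C\eps_1e^{-2c\lambda(t-t_1)}.
\]
Interpolating with the $H^{2j}$ bound of Lemma~\ref{crude}, we get the first estimate of the proposition.

By \eqref{p}, the difference between $Z_0$ and its heat flow is bounded in $H^{j-1}$ by
\[
C\int_{t_1}^t\|Z_{\ne}\|_{H^j}^2\dd t'\le C\nu^{-2j-3}\eps\eps_1\le\eps .
\]
These estimates improve \eqref{boot2} when $c_0$ is small. They therefore hold for all $t\ge t_1$.\qed

\section{Optimality of the exponent}\label{s7}

\begin{proof}[Proof of Theorem~\ref{sharp}]
We show that the waves create a mean magnetic field of size $\eps^2$, which separates the phases of $v^+$ and $v^-$ after a time of order $\eps^{-2}$. All variables are Eulerian.

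\emph{Step 1. Choice of the data.} Consider the linear equation $(\cA+\mathsf C_E)v=0$, and let $v_1(t,y)$ be the mode $k=1$ of its solution. The Fourier transform in $y$ of $e^{\ii ty}e^{\ii\beta t\mathsf S}v_1$ solves an ODE whose coefficient is $O(\av{t-\eta}^{-2})$. It therefore has a limit $\hat v_\infty(\eta)$ as $t\to\infty$. The map $\hat v_1(0)\mapsto\hat v_\infty$ is an isomorphism of $L^2([-1,1];\mathbb C^2)$.

Choose $\hat v_1(0)$ in this space so that none of $v_\infty^+$, $v_\infty^-$ and $v_1^+(0)-v_1^-(0)$ vanishes identically. This excludes only three proper subspaces. Let $(u_*,b_*)$ be the mean-free fields with amplitude $2\operatorname{Re}(v_1(0)e^{\ii x})$. Let $\alpha_*\not\equiv0$ be the mean-free potential of $b_*$, and put
\[
q=-\frac1{2\beta}\p_y^2(|\alpha_*|^2)_0,\qquad\Theta_\infty=v^+_\infty\overline{v^-_\infty}.
\]
These functions have compactly supported Fourier transforms, so they are real analytic. Since $(|\alpha_*|^2)_0$ is integrable and nonzero, $q'\not\equiv0$. Hence
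\begin{equation}\label{nonzero}
\Theta_\infty q'\not\equiv0.
\end{equation}

Write $\|f\|_{[j]}=\|\Lambda_t^jf\|_{L^2}$. Suppose, for a contradiction, that $\|(u,b)\|_{[10]}\le M\eps$ at all times along a subsequence. These solutions are global by Lemma~\ref{crude}. From now on, constants may depend on $M$. For $j\ge2$, the norm $\|\cdot\|_{[j]}$ is an algebra norm and controls $L^\infty$. For mean-free $f$,
\[
\|\sd^{-1}f\|_{[j]}+\|(\sd^*)^{-1}f\|_{[j]}\le C\av t^{-1}\|f\|_{[j+1]}.
\]
In particular, $\|u^2\|_{[9]}+\|\alpha_{\ne}\|_{[9]}\le C\eps/\av t$.

\emph{Step 2. The mean field.} Write $b_0$ for the horizontal component of the mean of $b$. The equation for $A$ gives
\begin{gather*}
\p_tb_0+\p_y^2(u^2\alpha_{\ne})_0=\mu\p_y^2b_0,\\
\tfrac12\p_t(|\alpha_{\ne}|^2)_0+(\beta+b_0)(u^2\alpha_{\ne})_0+\tfrac12\p_y(u^2|\alpha_{\ne}|^2)_0=\mu(\alpha_{\ne}\Delta\alpha_{\ne})_0.
\end{gather*}
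Since $\p_y(f_0)=(\Gamma f)_0$, it follows that
\[
\Big\|\p_t\Big(b_0-\frac1{2\beta}\p_y^2(|\alpha_{\ne}|^2)_0\Big)\Big\|_{L^\infty}\le C\big(\eps^3\av t^{-2}+\nu\eps\big).
\]
Integrating in time, we obtain
\begin{equation}\label{b0}
\|b_0(t)-\eps^2q\|_{L^\infty}\le C\big(\eps^2\av t^{-2}+\eps^3+\nu\eps t\big).
\end{equation}

\emph{Step 3. The relative phase.} Let $\mathsf c=\operatorname{diag}(Z_0^{-,1},Z_0^{+,1})$. Equation \eqref{v} and the identity in \eqref{null} give
\begin{equation}\label{vs}
\|(\cA+\mathsf c\p_x+\mathsf C_E)v\|_{[2]}\le C\big(\eps^2\av t^{-1}+\nu\eps\av t^2\big),\qquad\|\mathsf C_Ev\|_{[2]}\le C\eps\av t^{-2}.
\end{equation}
Consequently, $v/\eps$ converges in $\|\cdot\|_{[2]}$ to the linear solution of Step 1 on bounded time intervals. For the nonlinear solution, define
\[
\Theta=\eps^{-2}e^{2\ii\beta t}v_1^+\overline{v_1^-}.
\]
The bound on $\Gamma v$ gives $|\p_y\Theta|\le C$ at all times. By \eqref{vs},
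\[
|\p_t\Theta+2\ii b_0\Theta|\le C\big(\av t^{-2}+\eps\av t^{-1}+\nu\av t^2\big).
\]

Fix $r>0$ and $t_2\ge1$, and integrate from $t_2$ to $r\eps^{-2}$. Since $\nu\eps^{-6}\to0$, \eqref{b0} yields
\[
\Theta(r\eps^{-2})=\Theta(t_2)e^{-2\ii rq}+O(t_2^{-1})+o(1),
\]
uniformly in $y$. Let $\eps\to0$, and then $t_2\to\infty$. We find that $\Theta(r\eps^{-2})\to\Theta_\infty e^{-2\ii rq}$ uniformly. So $\Theta_\infty e^{-2\ii rq}$ is Lipschitz with a constant independent of $r$. Letting $r\to\infty$ contradicts \eqref{nonzero}.
\end{proof}

\end{document}
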